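\documentclass[11pt, a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OPT}{{\sf OPT}}
\newcommand{\loss}{{\rm loss}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{A $(1.1+\varepsilon)$-Approximation Algorithm for $(1,2)$-TSP\\ via Cycle-Restricted Two-Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The $(1,2)$-TSP asks for a cheapest Hamiltonian cycle in a complete graph whose edges cost one or two.
Up to an additive constant, it is a special case of the $2$-Edge-Connected Spanning Subgraph problem (2-ECSS).
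Its best known approximation ratio has been $8/7$ since the work of Berman and Karpinski in 2006.
We improve the ratio to $11/10+\varepsilon$ for every fixed $\varepsilon>0$, and the algorithm is the classical $k$-Opt heuristic with $k=2^{O(1/\varepsilon)}$.
The constant $11/10$ matches Zhong's lower bound for $k$-Opt, and it is smaller than the integrality gap of the subtour LP.
The result follows from a general theorem: for an arbitrary family of forbidden cycles, local search finds a $2$-matching avoiding them whose size is at least $9/10-\varepsilon$ times the maximum.
This theorem also improves the ratio for maximum path cover from $6/7$ to $9/10-\varepsilon$, and it gives the ratio $11/10+\varepsilon$ for 2-ECSS and graphic TSP in graphs of large constant minimum degree.
The proof builds on a recent argument of Noguchi and Terao for forbidden triangles and squares.
\end{abstract}

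\section{Introduction}

A common way to build a cheap tour or a sparse $2$-edge-connected network is to compute a $2$-matching or a $2$-edge-cover and then join its components.
Short cycles are the expensive components, so one tries to exclude them in the first step.
For the $2$-Edge-Connected Spanning Subgraph problem (2-ECSS), Kobayashi and Noguchi~\cite{KN23} obtained the ratio $1.3+\varepsilon$ by excluding triangles with Hartvigsen's algorithm~\cite{Har84,Har24}, and they asked for simpler algorithms and better ratios.
Squares can now also be excluded at an arbitrarily small loss~\cite{NT26}.
Once cycles of length five are excluded as well, finding a maximum $2$-matching is NP-hard (see~\cite{CP80}).
It is therefore natural to ask how much must be lost in order to exclude cycles of \emph{all} lengths.

The basic form of this question is the traveling salesman problem with costs one and two, or \emph{$(1,2)$-TSP}.
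The input is a complete graph in which each edge costs $1$ or $2$, and the goal is to find a cheapest \emph{tour}, that is, a cheapest Hamiltonian cycle.
Papadimitriou and Yannakakis~\cite{PY93} proved that the problem is APX-hard and gave a $7/6$-approximation algorithm, which also relies on Hartvigsen's algorithm.
Bl\"aser and Shankar Ram~\cite{BR05} improved the ratio to $65/56$, and in 2006 Berman and Karpinski~\cite{BK06} obtained $8/7$ by local search.
Adamaszek, Mnich, and Paluch~\cite{AMP18} gave a faster algorithm with the same ratio.
To the best of our knowledge, the ratio $8/7$ has not been improved.

We obtain the ratio $11/10+\varepsilon$ with the \emph{$k$-Opt} heuristic, which starts from any tour and replaces at most $k$ edges at a time as long as this gives a cheaper tour.

\begin{theorem}
\label{thm:main}
For every $0<\varepsilon<1$, there is an integer $k=2^{O(1/\varepsilon)}$ such that $k$-Opt is a $(11/10+\varepsilon)$-approximation algorithm for $(1,2)$-TSP.
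For fixed $\varepsilon$, it runs in deterministic polynomial time.
\end{theorem}

Zhong~\cite{Zho19} proved that the ratio of $k$-Opt for $(1,2)$-TSP is at least $11/10$ for every fixed $k$.
Thus the ratio of $k$-Opt tends to exactly $11/10$ as $k$ grows.
Since the subtour LP has integrality gap at least $10/9$ on $(1,2)$-TSP (see~\cite{QSWZ15}), the guarantee is better than any that can be proved relative to this LP.

We derive Theorem~\ref{thm:main} from a statement about an arbitrary family $\C$ of forbidden cycles.
A $2$-matching is \emph{$\C$-free} if it contains no member of $\C$.
A $\C$-free $2$-matching is \emph{$k$-optimal} if no larger one differs from it in at most $k$ edges.

\begin{theorem}
\label{thm:general}
Let $\C$ be a family of cycles in a graph, and let $g\ge 5$ be an integer such that every member of $\C$ has length $3$, $4$, or at least $g$.
Let $\varepsilon>0$ and $k\ge (12g)^{1+10/\varepsilon}$.
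If $M$ is a $k$-optimal $\C$-free $2$-matching and $O$ is any $\C$-free $2$-matching, then
\[
  |M|\ge \Big(1-\frac{1}{2g}-\varepsilon\Big)|O|.
\]
\end{theorem}

The value $g=5$ is allowed for every family $\C$, and it gives the ratio $9/10-\varepsilon$.
When all cycles are forbidden, this improves the ratio $6/7$ of~\cite{BK06} for the maximum path cover problem.
The constant $1-1/(2g)$ is best possible for each $g$ (Proposition~\ref{prop:tight}).

Theorem~\ref{thm:general} also has the following consequence for network design.

\begin{corollary}
\label{cor:ecss}
For every $\varepsilon>0$, there is an integer $\delta$ such that 2-ECSS and graphic TSP have deterministic polynomial-time $(11/10+\varepsilon)$-approximation algorithms on graphs of minimum degree at least $\delta$.
\end{corollary}

This case of 2-ECSS still contains $(1,2)$-TSP up to an additive constant (Remark~\ref{rem:reduction}).
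We do not improve the ratio for 2-ECSS in arbitrary graphs.

Our analysis follows a scheme of Noguchi and Terao~\cite{NT26}, described in Section~\ref{sec:NT}.
In the analysis only, a locally optimal solution is moved toward an optimal one by exchanges that keep its size.
We add two ingredients to this scheme.
First, a long forbidden cycle can block the exchanges at an end of a path, but the cycles blocking the two ends cannot overlap.
So a path that is blocked at both ends has at least $2g$ vertices, which is where the constant $1/10$ comes from.
Second, we show that an improvement found after the exchanges can be transferred back to the original solution even if the forbidden cycles have unbounded length.

\paragraph{Related Work}
It is NP-hard to approximate $(1,2)$-TSP within a factor smaller than $535/534$~\cite{KS12}.
For 2-ECSS, the ratio of~\cite{KN23} was improved to $5/4$ by Bosch-Calvo et al.~\cite{BGGHJL25} and to slightly less than $5/4$ by Hommelsheim, Lindermayr, and Liu~\cite{HLL26}.
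Noguchi and Terao~\cite{NT26} report the ratio $59/48+\varepsilon$, based on their result and a preprint of Jabal Ameli.

Bosch-Calvo, Grandoni, and Jabal Ameli~\cite{BGJ26} showed that local search is a PTAS for the maximum triangle-free $2$-matching problem, and Kobayashi and Noguchi~\cite{KN25} simplified the proof.
The result of~\cite{NT26} extends this PTAS to triangles and squares.

\section{Preliminary}

Graphs are undirected and, unless we speak of a multigraph, simple.
Let $G=(V,E)$ be a graph with $n=|V|\ge 3$.
We identify $F\subseteq E$ with the spanning subgraph $(V,F)$, and $d_F(v)$ is the degree of $v$ in it.
We write $F+e$ and $F-e$ for adding and deleting an edge, and $\sd$ for the symmetric difference.
For a path or a cycle $P$, we write $V(P)$ for its vertex set and $|P|$ for its number of edges.

A \emph{$2$-matching} is an edge set $M$ with $d_M(v)\le 2$ for all $v\in V$.
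Its components are cycles and paths, where an isolated vertex counts as a path.
A \emph{path cover} is a $2$-matching without cycles, and the \emph{maximum path cover problem} asks for one with the most edges.

Let $M$ be a $\C$-free $2$-matching.
A \emph{$t$-improvement} of $M$ is a set $F\subseteq E$ with $|F|\le t$ such that $M\sd F$ is a $\C$-free $2$-matching and $|M\sd F|>|M|$.
Thus $M$ is $k$-optimal if and only if it has no $k$-improvement.

In 2-ECSS we look for a $2$-edge-connected spanning subgraph with the fewest edges in a $2$-edge-connected graph.
In \emph{graphic TSP} we look for a shortest closed walk through all vertices of a connected graph.
Equivalently, we look for a smallest connected spanning multigraph that consists of copies of edges of $G$ and has all degrees even.

\section{Algorithm in Previous Work}

The algorithms in this paper are the standard local search algorithms, and only their analysis is new.
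This section recalls them, together with the method of analysis that we extend.

\subsection{Local Search for Tours and Two-Matchings}

For fixed $k$, a $k$-optimal $\C$-free $2$-matching is found by starting from the empty set and applying $k$-improvements as long as possible.
There are at most $n$ improving steps, and each takes $n^{O(k)}$ time and membership tests for $\C$.
Likewise, $k$-Opt makes at most $n$ improving steps on $(1,2)$-TSP, because the cost of a tour is an integer between $n$ and $2n$.

Given an instance of $(1,2)$-TSP, let $G=(V,E)$ be the graph of the edges of cost one, and let $\C$ consist of all cycles of $G$ with fewer than $n$ vertices.
The $\C$-free $2$-matchings are exactly the subsets of $E$ that extend to tours, and a tour $T$ has cost $2n-|T\cap E|$.
The two kinds of local search are related as follows.

\begin{lemma}
\label{lem:tour}
Let $T$ be a tour.
If $M=T\cap E$ has a $t$-improvement, then a cheaper tour can be obtained by replacing at most $5t$ edges of $T$.
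\end{lemma}

\begin{proof}
Let $F$ be a $t$-improvement and $M'=M\sd F$.
Since $|M|<|M'|\le n$, the components of $M$ are paths.
At most $2t$ of them contain an endpoint of an edge of $F$.
Let $W$ be the union of their vertex sets.
No edge of $M$ or $M'$ joins $W$ to $V\setminus W$.

Delete from $T$ the edges of $F\cap M$ and the at most $4t$ edges of cost two that are incident to $W$, and add $F\setminus M$.
The resulting set contains $M'$.
It agrees with $M'$ on $W$, it is a proper subgraph of $T$ on $V\setminus W$, and it has no edge between these two parts.
Hence it is a tour or a union of disjoint paths, and so it extends to a tour.
This tour costs at most $2n-|M'|<2n-|M|$ and omits at most $5t$ edges of $T$.
\end{proof}

\subsection{Analysis for Triangles and Squares}
\label{sec:NT}

\begin{theorem}[\mbox{Noguchi and Terao~\cite[Lemma 3]{NT26}}]
\label{thm:NT}
Suppose that every member of $\C$ has length $3$ or $4$.
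For every $0<\varepsilon<1$, there is $k=2^{O(1/\varepsilon)}$ such that the size of every $k$-optimal $\C$-free $2$-matching is at least $1-\varepsilon$ times the maximum.
\end{theorem}

Their proof fixes an optimal solution $O$ and has three parts.
At each vertex whose degree is smaller than in $O$, one can add an edge or make a small exchange that keeps the size and brings the solution closer to $O$.
If the solution is far from optimal, then many exchanges can be made at once, so an improvement appears within $O(1/\varepsilon)$ rounds.
Finally, this improvement is transferred back through the rounds, and its size grows by a constant factor in each round.

We do not use Theorem~\ref{thm:NT} itself, but we use this three-part scheme.
Two parts need new arguments for longer cycles.
The first part is false as soon as cycles of length five are forbidden.
The last part relies on the fact that a forbidden cycle meeting an exchange lies in a small ball around it.
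Lemmas~\ref{lem:path} and~\ref{lem:back} below replace these two parts.

\section{Analysis via Exchanges at Short Paths}

In Sections~\ref{sec:exchange} and~\ref{sec:simultaneous}, we fix $G$, $\C$, and $g$ as in Theorem~\ref{thm:general}, together with a $\C$-free $2$-matching $O$.
Section~\ref{sec:exchange} finds an exchange at every path that is too short for its share of $O$.
Section~\ref{sec:simultaneous} makes many exchanges at once and transfers improvements back through them.
We prove Theorems~\ref{thm:main} and~\ref{thm:general} in Section~\ref{sec:proof}, tightness in Section~\ref{sec:tight}, and Corollary~\ref{cor:ecss} in Section~\ref{sec:ecss}.

\subsection{Existence of an Exchange}
\label{sec:exchange}

Let $N$ be a $\C$-free $2$-matching, and let $P$ be a path component of $N$ with at most $2g-1$ vertices.
An \emph{exchange at $P$} is an operation of one of the following two types.
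\begin{enumerate}
\item[(E1)] Replace $P$ with a $\C$-free $2$-matching $Q$ of the subgraph of $G$ induced by $V(P)$, where $|Q|=|P|$ and $|Q\cap O|>|P\cap O|$.
\item[(E2)] Replace $P$ with a path $Q$ in $G$, where $V(Q)=V(P)$ and $|Q\cap O|=|P\cap O|$.
Then add an edge $vx\in O$, where $v$ is an end of $Q$ and $x\notin V(P)$, and delete an edge $xy\in N\setminus O$.
\end{enumerate}
In (E2) we allow $Q=P$, and we call $x$ the \emph{target} and $xy$ the \emph{outer edge}.
Note that $y\notin V(P)$, because $P$ is a component of $N$.
The \emph{support} of the exchange is $V(P)$ in (E1) and $V(P)\cup\{x,y\}$ in (E2).

An exchange keeps $|N|$ and increases $|N\cap O|$.
It changes at most $2|V(P)|\le 4g-2$ edges, and every changed edge has both endpoints in the support.

For a component $P$ of $N$, define
\[
  \loss(P)=\frac12\sum_{v\in V(P)}d_O(v)-|P|.
\]
The losses of all components add up to $|O|-|N|$.
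Each loss is a multiple of $1/2$.
It is at most $0$ for a cycle and at most $1$ for a path.

The next lemma is the core of the proof.
It uses rotations of paths in the sense of P\'osa~\cite{Pos76}, and its second step is a variant of the treatment of triangles and squares in~\cite[Lemma~5]{NT26}.

\begin{lemma}
\label{lem:path}
Let $N$ be a $4g$-optimal $\C$-free $2$-matching, and let $P$ be a path component of $N$ with $\loss(P)>|P|/(2g-1)$.
Then $|V(P)|\le 2g-1$, and there is an exchange at $P$.
\end{lemma}

\begin{proof}
Let $m=|V(P)|=|P|+1$.
Since $\loss(P)\le 1$, we have $m\le 2g-1$.
Since $\loss(P)>0$, we have
\begin{equation}
\label{eq:degree}
  \sum_{v\in V(P)}d_O(v)\ge 2m-1.
\end{equation}
Suppose that there is no exchange at $P$.
By (E1),
\begin{equation}
\label{eq:best}
  \text{no path with vertex set $V(P)$ has more edges in $O$ than $P$ has.}
\end{equation}
Call a path $Q$ in $G$ \emph{tied} if $V(Q)=V(P)$ and $|Q\cap O|=|P\cap O|$.
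We derive a contradiction in three steps.

\medskip
\noindent\textbf{Step 1.}
\emph{Let $Q=v_1v_2\cdots v_m$ be tied, and let $v_1x\in O\setminus Q$.
Then $x=v_j$ for some $j$ with $3\le j\le m-1$, and}
\begin{equation}
\label{eq:chord}
  v_{j-1}v_j\in O,\qquad v_jv_{j+1}\notin O,\qquad v_1v_2\cdots v_jv_1\in\C.
\end{equation}

Suppose first that $x\notin V(P)$.
If $d_N(x)\le 1$, then replacing $P$ with $Q$ and adding $v_1x$ joins two different paths.
This gives a $4g$-improvement, a contradiction.
If $d_N(x)=2$, then some edge $xy\in N$ is not in $O$, because $v_1x\in O\setminus N$ and $d_O(x)\le2$.
This gives an exchange of type (E2), again a contradiction.
Hence $x=v_j$ for some $j$, and $j\ge3$ because $G$ is simple.

The edge set $Q+v_1v_j-v_{j-1}v_j$ is a path with vertex set $V(P)$, so $v_{j-1}v_j\in O$ by~\eqref{eq:best}.
Let $Z$ be the cycle $v_1v_2\cdots v_jv_1$.

Suppose that $j=m$.
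If $Z\notin\C$, then replacing $P$ with $Z$ gives a $4g$-improvement.
If $Z\in\C$, then $Z$ has an edge outside $O$, and deleting it from $Z$ leaves a path that violates~\eqref{eq:best}.
Hence $j\le m-1$.

The two edges of $O$ at $v_j$ are $v_1v_j$ and $v_{j-1}v_j$, so $v_jv_{j+1}\notin O$.
Finally, $Q+v_1v_j-v_jv_{j+1}$ consists of $Z$ and a path, and it has more edges in $O$ than $P$ has.
As there is no exchange of type (E1), we get $Z\in\C$.

\medskip
From now on, let $Q=v_1v_2\cdots v_m$ be a tied path that minimizes the number of ends incident to an edge of $Q\cap O$.
We have $m\ge2$, since otherwise~\eqref{eq:degree} would contradict Step~1.

\medskip
\noindent\textbf{Step 2.}
\emph{If $d_O(v_1)=2$, then $v_1v_j\in O\setminus Q$ for some $j\ge g$.}

Suppose not.
By Step~1 and the assumption on the lengths in $\C$, every edge of $O\setminus Q$ at $v_1$ is $v_1v_3$ or $v_1v_4$.
These two edges cannot both be in $O$, because~\eqref{eq:chord} gives $v_3v_4\notin O$ for $j=3$ and $v_3v_4\in O$ for $j=4$.
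So the edges of $O$ at $v_1$ are $v_1v_2$ and $v_1v_j$, where $j\in\{3,4\}$.

If $j=3$, then by~\eqref{eq:chord} the triangle $v_1v_2v_3v_1$ belongs to $\C$ and is contained in $O$, which is impossible.
If $j=4$, then $m\ge5$ and the square $v_1v_2v_3v_4v_1$ belongs to $\C$.
Its edges $v_1v_2$, $v_3v_4$, and $v_1v_4$ are in $O$, so $v_2v_3\notin O$.
The path $v_3v_2v_1v_4v_5\cdots v_m$ is tied and has the same last edge as $Q$.
Its first edge is not in $O$, whereas the first edge of $Q$ is.
This contradicts the choice of $Q$.

\medskip
\noindent\textbf{Step 3.}
\emph{The two ends of $Q$ together yield a path that violates~\eqref{eq:best}.}

By~\eqref{eq:degree}, some end of $Q$ has degree two in $O$, and we may assume that it is $v_1$.
By Steps~1 and~2, there is an index $j$ with
\[
  g\le j\le m-1,\qquad v_1v_j\in O\setminus Q,\qquad v_jv_{j+1}\notin O.
\]
In particular $|P|\ge g$, so $\loss(P)>g/(2g-1)>1/2$.
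Thus $\loss(P)=1$, which implies $d_O(v_m)=2$.
Applying Steps~1 and~2 to the reverse of $Q$, we obtain an index $i$ with
\[
  2\le i\le m+1-g,\qquad v_mv_i\in O\setminus Q,\qquad v_iv_{i+1}\in O,\qquad v_{i-1}v_i\notin O.
\]
Since $m\le 2g-1$, we have $i\le g\le j$.
Moreover $i\ne j$, because $v_iv_{i+1}\in O$ and $v_jv_{j+1}\notin O$.
Therefore $2\le i<j$, and
\[
  v_{i-1},\dots,v_1,\ \ v_j,\dots,v_m,\ \ v_i,\dots,v_{j-1}
\]
is a path with vertex set $V(P)$.
It arises from $Q$ by adding $v_1v_j$ and $v_mv_i$ and deleting $v_{i-1}v_i$ and $v_{j-1}v_j$.
Both added edges are in $O$, while $v_{i-1}v_i$ is not.
This contradicts~\eqref{eq:best}.
\end{proof}

\subsection{Simultaneous Exchanges}
\label{sec:simultaneous}

We first show that a $2$-matching that is much smaller than $O$ admits many exchanges that do not interfere with each other.

\begin{lemma}
\label{lem:many}
Let $N$ be a $4g$-optimal $\C$-free $2$-matching with $|N|<(1-\frac1{2g}-\varepsilon)|O|$.
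Then $N$ admits more than $\varepsilon|O|/10$ exchanges with pairwise disjoint supports.
\end{lemma}

\begin{proof}
Let $r$ be the number of path components $P$ with $\loss(P)>|P|/(2g-1)$.
Each of them has loss at most one.
Summing the losses of all components gives $|O|-|N|\le r+|N|/(2g-1)$, and hence
\[
  r\ge |O|-\frac{2g}{2g-1}|N|>\varepsilon|O|.
\]
By Lemma~\ref{lem:path}, we can choose one exchange at each of these $r$ paths.
If the supports of two chosen exchanges intersect, then one of the following holds.
\begin{enumerate}
\item[(a)] The outer edge of one exchange lies on the path of the other.
\item[(b)] The outer edges of the two exchanges have a common endpoint.
\end{enumerate}
There are at most $r$ pairs of type (a), since an edge of $N$ lies on only one component.

To count the pairs of type (b), fix an exchange with outer edge $xy$.
If the outer edge of a chosen exchange contains $x$ or $y$, then its target is $x$, $y$, or a neighbor of one of them in $N$.
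There are at most four such vertices.
Each vertex is the target of at most two chosen exchanges, because they use different edges of $O$ at that vertex.
So the fixed exchange is in at most seven pairs of type (b), and there are at most $7r/2$ such pairs in total.

The intersection graph of the $r$ supports thus has average degree at most $9$.
By Tur\'an's theorem, it has an independent set of size at least $r/10$.
\end{proof}

Next we transfer an improvement back through such a family.
If we keep only the exchanges that touch the improvement, then long forbidden cycles may appear.
The point is that each of them can be destroyed by one further exchange, and this exchange creates no new forbidden cycle.

\begin{lemma}
\label{lem:back}
Let $N$ be a $\C$-free $2$-matching, let $\X$ be a family of exchanges with pairwise disjoint supports, and let $N'$ be obtained from $N$ by performing all of them.
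Then $N'$ is a $\C$-free $2$-matching with $|N'|=|N|$ and $|N'\cap O|\ge|N\cap O|+|\X|$.
Moreover, if $N'$ has a $t$-improvement, then $N$ has a $12gt$-improvement.
\end{lemma}

\begin{proof}
We use the following observation.
\begin{quote}
$(*)$ Let $H$ be a $2$-matching, not necessarily $\C$-free, that has the same edges as $N$ at every vertex in the support of an exchange.
Then performing the exchange on $H$ gives a $2$-matching of size $|H|$ and creates no new member of $\C$.
\end{quote}
Indeed, the path $P$ of the exchange is also a component of $H$, and the claims on the degrees and the size are immediate.
In (E1), the only new cycles are those of $Q$, which is $\C$-free.
In (E2), the set $V(P)$ afterwards induces a path and is joined to the other vertices by the single edge $vx$, so no new edge lies on a cycle.

An exchange changes only edges inside its own support.
Hence we can perform any subfamily of $\X$ on $N$ one exchange at a time, and $(*)$ applies at each step.
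The result is always a $\C$-free $2$-matching of size $|N|$, and each step increases the number of edges in $O$.
This proves the first assertion.

Let $F$ be a $t$-improvement of $N'$, and let $U$ be the set of endpoints of the edges in $F$.
Let $\X_0$ consist of the exchanges in $\X$ whose supports meet $U$.
Since the supports are disjoint, $|\X_0|\le|U|\le 2t$.
Let $N^\circ$ be obtained from $N$ by performing $\X_0$, and put $H=N^\circ\sd F$.

The sets $N^\circ$ and $N'$ have the same edges at every vertex of $U$.
So $H$ has the same edges as $N'\sd F$ at each vertex of $U$, and the same edges as $N^\circ$ at every other vertex.
Therefore $H$ is a $2$-matching.
Since $F\cap N^\circ=F\cap N'$, we also have $|H|=|N'\sd F|>|N|$.

The support of an exchange in $\X\setminus\X_0$ avoids $U$ and all the other supports.
Thus $H$ has the same edges as $N$ at its vertices.
We can therefore perform any subfamily of $\X\setminus\X_0$ on $H$, with $(*)$ applying at each step.
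Performing the whole of $\X\setminus\X_0$ turns $H$ into $N'\sd F$.

Consider the members of $\C$ contained in $H$.
They are vertex-disjoint, and each contains an edge of $F$ because $N^\circ$ is $\C$-free.
So there are at most $t$ of them.
None of them is contained in $N'\sd F$, and hence each loses an edge in some exchange of $\X\setminus\X_0$.
Choose one such exchange for each of these cycles, and perform the chosen exchanges on $H$.
This destroys all members of $\C$ in $H$, and by $(*)$ it creates none.

The result $H'$ is a $\C$-free $2$-matching with $|H'|=|H|>|N|$.
It differs from $N$ by $F$ and at most $3t$ exchanges, so
$|H'\sd N|\le t+3t(4g-2)\le 12gt$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:general}}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that $|M|<(1-\frac1{2g}-\varepsilon)|O|$.
We construct $\C$-free $2$-matchings $N_0,N_1,\dots$ of size $|M|$, starting with $N_0=M$.
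If $N_s$ has a $4g$-improvement, we stop.
Otherwise, we obtain $N_{s+1}$ from $N_s$ by performing the exchanges given by Lemma~\ref{lem:many}.
By Lemma~\ref{lem:back}, $N_{s+1}$ is a $\C$-free $2$-matching of size $|M|$, and
\[
  |N_{s+1}\cap O|>|N_s\cap O|+\frac{\varepsilon}{10}|O|.
\]
Hence the construction stops at some index $s\le10/\varepsilon$.
Applying the second assertion of Lemma~\ref{lem:back} $s$ times, we find an improvement of $M$ of size at most $4g(12g)^s\le k$.
This contradicts the $k$-optimality of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t=\lceil 60^{1+10/\varepsilon}\rceil$ and $k=5t$.
Let $G=(V,E)$ be the graph of the edges of cost one, and let $\C$ consist of its cycles with fewer than $n$ vertices.
Let $T$ be the tour returned by $k$-Opt, and let $T^*$ be an optimal tour, whose cost we denote by $\OPT$.
Put $M=T\cap E$ and $O=T^*\cap E$.

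By Lemma~\ref{lem:tour}, $M$ is $t$-optimal.
Theorem~\ref{thm:general} with $g=5$ gives $|M|\ge(\frac9{10}-\varepsilon)|O|$.
Since $\OPT=2n-|O|$ and $|O|\le n\le\OPT$, the cost of $T$ is
\[
  2n-|M|\le \OPT+\Big(\frac1{10}+\varepsilon\Big)|O|\le\Big(\frac{11}{10}+\varepsilon\Big)\OPT.
\]
The running time is $n^{O(k)}$.
\end{proof}

\subsection{Tightness}
\label{sec:tight}

The lower bound $11/10$ for $k$-Opt, which corresponds to $g=5$, is due to Zhong~\cite{Zho19}.
For completeness, we give a short proof of the bound for every $g$.

\begin{proposition}
\label{prop:tight}
For all integers $g\ge5$ and $k\ge1$, there is a Hamiltonian graph $G$ of girth $g$ with the following property.
If $\C$ consists of all non-Hamiltonian cycles of $G$, then some $k$-optimal $\C$-free $2$-matching has size $(1-\frac1{2g})n$.
\end{proposition}

\begin{proof}
Take a connected $4$-regular graph $\Gamma$ of girth larger than $\max\{g,k\}$~\cite{ES63}, and fix an Euler tour of it.
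The tour passes each vertex $w$ twice.
For each passage, create a cycle $z_1z_2\cdots z_gz_1$, and attach the two edges of $\Gamma$ used in this passage to $z_2$ and $z_3$, respectively.
Join the vertices $z_g$ and $z'_g$ of the two cycles of $w$ by an edge.
The resulting graph $G$ has girth $g$.
It is Hamiltonian, since we can follow the Euler tour and traverse each new cycle without its edge $z_2z_3$.
Let $M$ consist of the paths $z_1\cdots z_gz'_g\cdots z'_1$, one for each $w$.
Then $|M|=n-|V(\Gamma)|=(1-\frac1{2g})n$.

Let $M'$ be a $\C$-free $2$-matching with $|M\sd M'|\le k$.
The edges of $\Gamma$ used by $M'$ form a forest $X$, because there are at most $k$ of them.
For a vertex $w$ of $\Gamma$, let $a(w)$ be the sum of $2-d_{M'}(v)$ over the $2g$ vertices $v$ created for $w$.
Then $a(w)\equiv d_X(w)\pmod 2$.

Suppose that all vertices of one of the new cycles $Z$ have degree two in $M'$.
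Only three edges of $G$ leave $Z$, and $Z\in\C$.
So exactly two edges of $M'$ leave $Z$, and $M'\cap Z$ is a spanning path of $Z$.
The ends of this path are adjacent on $Z$ and belong to $\{z_2,z_3,z_g\}$.
As $g\ge5$, they are $z_2$ and $z_3$, and both edges of $\Gamma$ at $Z$ are in $X$.

It follows that $a(w)\ge2$ if $d_X(w)\le1$, and that $a(w)\ge1$ if $d_X(w)\le3$.
Together with the parity, this gives $a(w)\ge4-d_X(w)$ whenever $d_X(w)\ge1$.
Hence the values $a(w)$ on a tree of $X$ with $s\ge2$ vertices add up to at least $4s-2(s-1)>2s$, while an isolated vertex contributes at least $2$.
Therefore $2n-2|M'|=\sum_w a(w)\ge2|V(\Gamma)|$, that is, $|M'|\le|M|$.
\end{proof}

For $g=5$, the ends of the paths of $M$ are pairwise nonadjacent in $G$.
Give cost one to the edges of $G$ and cost two to all other pairs.
Then every tour containing $M$ costs $11n/10$ and cannot be improved by replacing at most $k/2$ edges, whereas the optimal cost is $n$.

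\subsection{Proof of Corollary~\ref{cor:ecss}}
\label{sec:ecss}

Let $G$ be the input graph, let $\OPT\ge n$ be the optimal value of either problem, and let $\nu$ be the maximum size of a path cover of $G$.
An optimal solution is a $2$-edge-connected spanning multigraph, so it has an ear decomposition with $\OPT-n+1$ ears.
The first ear minus an edge, together with the nonempty interiors of the other ears, is a path cover with at most this many paths.
This gives the standard bound
\begin{equation}
\label{eq:ears}
  \OPT\ge 2n-\nu-1.
\end{equation}

Since the minimum degree is at least $\delta$, the greedy algorithm finds a dominating set of size $O(n\log\delta/\delta)$; see~\cite[Section 1.2]{AS16}.
As long as a dominating set induces a disconnected subgraph, two of its components can be joined by adding at most two vertices.
We thus obtain a dominating set $D$ of size $O(n\log\delta/\delta)$ that induces a connected subgraph.
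Let $S$ be a spanning tree of this subgraph.
We choose $\delta$ so large that $2|D|\le\varepsilon n/2$.

By Theorem~\ref{thm:general} with all cycles forbidden, we can compute a path cover $M$ with $|M|\ge(\frac9{10}-\frac\varepsilon2)\nu$.
For each vertex $v\notin D$, add to $M$ exactly $2-d_M(v)$ copies of an edge from $v$ to $D$.
This adds at most $2n-2|M|$ edges.
After adding $S$ as well, we have a connected spanning multigraph whose vertices of odd degree all lie in $D$.
Adding one more copy of a suitable subset of $S$ makes all degrees even.
By~\eqref{eq:ears}, the number of edges in the resulting multigraph $H$ is at most
\[
  2n-|M|+2(|D|-1)\le\OPT+\Big(\frac1{10}+\frac\varepsilon2\Big)n+2|D|\le\Big(\frac{11}{10}+\varepsilon\Big)\OPT.
\]
This proves the statement for graphic TSP.

For 2-ECSS, note that $H$ is $2$-edge-connected, and remove its parallel edges as in~\cite[Section~1]{SV14}.
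While some edge has more than one copy, delete a copy.
If a remaining copy becomes a bridge, add another edge of $G$ across this cut, which exists because $G$ is $2$-edge-connected.
We end with a $2$-edge-connected spanning subgraph of $G$ that is no larger than $H$. \qed

\begin{remark}
\label{rem:reduction}
Let $G$ be the graph of the edges of cost one in an instance of $(1,2)$-TSP on $n$ vertices.
Add $\delta\ge2$ new vertices, each adjacent to all other vertices.
The resulting graph $G^+$ has minimum degree at least $\delta$.
A tour of cost $n+p$ gives a path cover of $G$ with $\max\{p,1\}$ paths.
Joining their ends to the new vertices gives a solution of 2-ECSS in $G^+$ with $n+p+O(\delta)$ edges.
Conversely, take a solution with $n+p$ edges.
The ear argument above, followed by deleting the new vertices, gives a path cover of $G$ with at most $p+1$ paths, and hence a tour of cost at most $n+p+1$.
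So any constant smaller than $11/10$ in Corollary~\ref{cor:ecss} would also give a ratio smaller than $11/10$ for $(1,2)$-TSP.
\end{remark}

\section{Concluding Remarks}

We have shown that local search loses at most a $1/10+\varepsilon$ fraction of the edges of a maximum $\C$-free $2$-matching, whichever cycles are forbidden.
This gives the ratio $11/10+\varepsilon$ for $(1,2)$-TSP and determines the limiting ratio of $k$-Opt.
Our value of $k$ is far too large for practical use.
The proof shows that the ratio of $k$-Opt is $11/10+O(1/\log k)$, and we do not know the true rate of convergence.
It also remains open whether another algorithm achieves a ratio below $11/10$.

For 2-ECSS in arbitrary graphs, the ends of the paths cannot always be attached to a small core, and our argument does not apply.
A version of Lemma~\ref{lem:path} that takes small cuts into account would be a natural next step.

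\begin{thebibliography}{99}

\bibitem{AMP18}
A.~Adamaszek, M.~Mnich, and K.~Paluch.
New approximation algorithms for $(1,2)$-TSP.
In \emph{Proceedings of ICALP}, 2018.

\bibitem{AS16}
N.~Alon and J.~H. Spencer.
\emph{The Probabilistic Method}.
Wiley, fourth edition, 2016.

\bibitem{BK06}
P.~Berman and M.~Karpinski.
$8/7$-approximation algorithm for $(1,2)$-TSP.
In \emph{Proceedings of SODA}, pages 641--648, 2006.

\bibitem{BR05}
M.~Bl\"aser and L.~Shankar Ram.
An improved approximation algorithm for TSP with distances one and two.
In \emph{Proceedings of FCT}, 2005.

\bibitem{BGGHJL25}
M.~Bosch-Calvo, M.~Garg, F.~Grandoni, F.~Hommelsheim, A.~Jabal Ameli, and A.~Lindermayr.
A $5/4$-approximation for two-edge connectivity.
In \emph{Proceedings of STOC}, pages 653--664, 2025.

\bibitem{BGJ26}
M.~Bosch-Calvo, F.~Grandoni, and A.~Jabal Ameli.
A PTAS for triangle-free $2$-matching.
\emph{Mathematical Programming}, 2026.

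\bibitem{CP80}
G.~Cornu\'ejols and W.~Pulleyblank.
A matching problem with side conditions.
\emph{Discrete Mathematics}, 29(2):135--159, 1980.

\bibitem{ES63}
P.~Erd\H{o}s and H.~Sachs.
Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl.
\emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe}, 12:251--257, 1963.

\bibitem{Har84}
D.~Hartvigsen.
\emph{Extensions of Matching Theory}.
PhD thesis, Carnegie Mellon University, 1984.

\bibitem{Har24}
D.~Hartvigsen.
Finding triangle-free $2$-factors in general graphs.
\emph{Journal of Graph Theory}, 106(3):581--662, 2024.

\bibitem{HLL26}
F.~Hommelsheim, A.~Lindermayr, and Z.~Liu.
A better-than-$5/4$-approximation for two-edge connectivity.
In \emph{Proceedings of SODA}, pages 1468--1520, 2026.

\bibitem{KS12}
M.~Karpinski and R.~Schmied.
On approximation lower bounds for TSP with bounded metrics.
arXiv:1201.5821, 2012.

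\bibitem{KN23}
Y.~Kobayashi and T.~Noguchi.
An approximation algorithm for two-edge-connected subgraph problem via triangle-free two-edge-cover.
In \emph{Proceedings of ISAAC}, 2023.

\bibitem{KN25}
Y.~Kobayashi and T.~Noguchi.
Validating a PTAS for triangle-free $2$-matching via a simple decomposition theorem.
In \emph{Proceedings of SOSA}, pages 281--289, 2025.

\bibitem{NT26}
T.~Noguchi and T.~Terao.
A simple PTAS for square-free $2$-matching.
arXiv:2612.02081, 2026.

\bibitem{PY93}
C.~H. Papadimitriou and M.~Yannakakis.
The traveling salesman problem with distances one and two.
\emph{Mathematics of Operations Research}, 18(1):1--11, 1993.

\bibitem{Pos76}
L.~P\'osa.
Hamiltonian circuits in random graphs.
\emph{Discrete Mathematics}, 14(4):359--364, 1976.

\bibitem{QSWZ15}
J.~Qian, F.~Schalekamp, D.~P. Williamson, and A.~van Zuylen.
On the integrality gap of the subtour LP for the $1,2$-TSP.
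\emph{Mathematical Programming}, 150(1):131--151, 2015.

\bibitem{SV14}
A.~Seb\H{o} and J.~Vygen.
Shorter tours by nicer ears: $7/5$-approximation for the graph-TSP, $3/2$ for the path version, and $4/3$ for two-edge-connected subgraphs.
\emph{Combinatorica}, 34(5):597--629, 2014.

\bibitem{Zho19}
X.~Zhong.
On the approximation ratio of the $k$-Opt and Lin--Kernighan algorithm.
arXiv:1909.12755.

\end{thebibliography}

\end{document}
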